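\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}{Question}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}

\begin{document}

\title{$C^0$-density of smooth Riemannian metrics with Bernoulli geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold which is either stably parallelizable of dimension at least two, or of dimension two or three. We prove that every Riemannian metric on $M$ is a uniform limit of smooth metrics whose geodesic flows are Bernoulli with respect to the Liouville measure.
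\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold with geodesic flow $\varphi_t$. When we call $\varphi_t$ ergodic or Bernoulli, we refer to its action on the unit tangent bundle with the Liouville measure.

In negative curvature both properties always hold, by work of Hopf \cite{Hop39}, Anosov \cite{Ano67}, Ornstein--Weiss \cite{OW73} and Ratner \cite{Rat74}. On other manifolds they have been obtained by construction. Donnay \cite{Don88} did this on the $2$-sphere using focusing caps, and Burns and Gerber \cite{BG89} made the example real analytic. Katok and Burns \cite{KB94} multiplied a cap by a circle and treated all closed $3$-manifolds. Burns and Gerber \cite{BG94} allowed such tubes to cross, treated products of manifolds of dimension at most three, and asked whether every closed manifold carries an ergodic metric. Recently Burns, Gedeon and Ruan \cite{BGR26} reached all products of spheres, and Chen and Yang \cite{CY26} found a positively curved Bernoulli metric on $S^2$.

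Each of these constructions yields metrics of a very particular shape. One would like to know whether ergodicity restricts the shape of a manifold at all.

\begin{question}\label{Q}
Can a prescribed Riemannian metric be approximated by smooth metrics with ergodic geodesic flow?
\end{question}

In the $C^\infty$ topology the answer is no, because of KAM theory (see \cite[Section 8]{BM21}). There are some positive results of a related kind. Katok \cite{Kat73} approximated the round sphere by ergodic Finsler metrics. Liu--Liu--Ures--Zhang \cite{LLUZ26} and Clarke \cite{Cla26} approximated the round $2$-sphere by Riemannian metrics of positive Liouville entropy. Closest to Question \ref{Q} is the theorem of Donnay and Pugh \cite{DP04}, who make any closed surface in $\RR^3$ ergodic by attaching small caps. The surface moves very little as a set. However, a cap of fixed shape stays at a definite Lipschitz distance from a flat disc no matter how it is scaled, so this does not approximate the metric tensor.

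We answer Question \ref{Q} affirmatively in the $C^0$ topology, for a class of manifolds which includes spheres and tori of all dimensions.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq2$ such that $TM\oplus\RR$ is a direct sum of line bundles. For every Riemannian metric $g$ on $M$ and every $\eps>0$ there is a $C^\infty$ metric $g'$ with
$$(1+\eps)^{-1}g\leq g'\leq(1+\eps)g$$
whose geodesic flow is Bernoulli. Its Lyapunov exponents transverse to the flow are almost everywhere nonzero.
\end{thm}

\begin{cor}
Smooth metrics with Bernoulli geodesic flow are $C^0$-dense on each of the following closed connected manifolds of dimension at least two:
\begin{enumerate}
\item stably parallelizable manifolds, such as products of spheres, exotic spheres, compact Lie groups and hypersurfaces of Euclidean space;
\item all surfaces and all $3$-manifolds;
\item real projective spaces.
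\end{enumerate}
\end{cor}
\begin{proof}
The hypothesis of Theorem \ref{thm:main} is standard in cases (1) and (3). In case (2), a bundle of rank $n+1$ over $M$ is determined by $w_1$ and $w_2$, and $w_2(M)=w_1(M)^2$. Hence $TM\oplus\RR\cong L\oplus L\oplus L\oplus\RR^{n-2}$, where $L$ is the orientation bundle.
\end{proof}

In particular, every round sphere and every flat torus of dimension at least two is a uniform limit of Bernoulli metrics. On the manifolds above, ergodicity cannot be ruled out by an open condition on the volume, the distance function or finitely many Laplace eigenvalues.

The hypothesis on $TM$ is a real limitation of our method. Our metrics are locally products of surfaces and lines, so their Pontryagin forms vanish. We prove nothing about $\mathbb{C}\mathbf{P}^2$, for instance.

\subsection*{Outline of the proof and plan of the paper}
Suppose first that $M$ is a surface. We approximate $g$ by a flat metric with cone angles close to $2\pi$. A cone angle larger than $2\pi$ can be smoothed with negative curvature. A smaller one is replaced by a \emph{weak cap}, which is almost isometric to a flat disc and still focuses every geodesic that passes near its centre. The focal length is large compared with the curved part of the cap, but the cap can be scaled down until there is room to defocus. Donnay and Liverani \cite{DL91} used this mechanism for potentials on the torus.

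In higher dimensions the cone points become submanifolds of codimension two. They can be replaced by caps only if they cross orthogonally, which is false for a general polyhedral metric. Our main geometric result is that an arbitrary metric can nevertheless be approximated by \emph{split} metrics, whose curvature lies in finitely many closed, mutually orthogonal product tubes. We first make the metric diagonal in a system of cubical coordinates. We then build each diagonal coefficient by inserting many thin slabs. The edge of a slab is a dislocation, as in the two-dimensional construction of Kupferman and Maor \cite{KM15}. The point is to arrange that these edges are closed product tubes.

The resulting metric is too intricate for the induction on dimension used in \cite{BG94,BGR26}. We therefore prove a general criterion, Theorem \ref{thm:criterion}, which requires only transitive holonomy and a single geodesic of rank one.

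The paper is arranged as follows.
\begin{enumerate}
\item Section \ref{sec:split} introduces split metrics and an operation which rounds corners.
\item Section \ref{sec:grid} uses this operation to construct cubical coordinates. This is the only place where the hypothesis on $TM$ enters.
\item Section \ref{sec:approx} approximates any metric by split metrics.
\item Section \ref{sec:construction} inserts weak caps, whose existence is proved in Appendix \ref{app}.
\item Section \ref{sec:bernoulli} proves the criterion and then Theorem \ref{thm:main}.
\end{enumerate}

\section{Split metrics and walls}\label{sec:split}

\subsection{Lipschitz approximation}
We say that a closed Riemannian manifold is \emph{approximated} by the members of some class if, for every $\eps>0$, it admits a $(1+\eps)$-bi-Lipschitz homeomorphism onto a member of the class. The following classical fact, proved by mollification, lets us work with this notion.

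\begin{fact}[\cite{Shi66,Kar77}]\label{fact:smooth}
Given $n$ and $\eps>0$, there is $\delta>0$ such that any two closed smooth Riemannian $n$-manifolds related by a $(1+\delta)$-bi-Lipschitz homeomorphism are related by a $(1+\eps)$-bi-Lipschitz diffeomorphism.
\end{fact}

\subsection{Tubes and collars}
Let $(X,g)$ be a Riemannian manifold, not necessarily closed.

\begin{dfn}[Factors]
A \emph{factor} is a smooth map $\pi$ from an open subset of $X$ to a Riemannian manifold $S$ without boundary such that:
\begin{itemize}
\item near each point of its domain, $\pi$ is the projection of a Riemannian product;
\item preimages of compact subsets of $S$ are closed in $X$.
\end{itemize}
If $S$ is a surface which is flat outside a compact set, $\pi$ is a \emph{tube}. If $S$ is an interval with a marked point, $\pi$ is a \emph{collar}, and the preimage of the marked point is its \emph{wall}. Two factors are \emph{orthogonal} if their gradient directions are orthogonal wherever both are defined. In particular, disjoint factors are orthogonal.
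\end{dfn}

\begin{dfn}[Systems]
A \emph{system} is a finite family of pairwise orthogonal tubes and collars such that the curvature tensor of $g$ is the sum of the pullbacks of the curvature tensors of the tubes. The metric is \emph{split} if it has a system. The \emph{cells} of a system are the components of the complement of its walls. A \emph{domain} is a closed codimension zero submanifold whose boundary consists of components of walls.
\end{dfn}

\begin{rmk}
Near each point, a split metric is the product of the factors defined there and a flat manifold. We freely shrink the base of a collar around its marked point, and the base of a tube around the support of its curvature. We may also replace a collar by several disjoint thinner ones, which adds \emph{parallel} walls to the system.
\end{rmk}

\subsection{Rounding corners}

\begin{lem}\label{lem:round}
Let $A,A'$ be domains, and let $u,u'$ be the collars of their boundaries, increasing outwards. After an arbitrarily small uniform change of the metric, the system can be enlarged so that it has a domain $\widehat A$ lying between $A\cap A'$ and the intersection of arbitrarily thin neighborhoods of $A$ and $A'$. Moreover:
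\begin{enumerate}
\item the change of metric is the pullback of a tensor by $(u,u')$;
\item the collar $r$ of $\del\widehat A$ is a function of $u$ and $u'$, and $dr=a\,du+a'du'$ with $a,a'\geq0$, where $a$ vanishes away from $\del A$ and $a'$ vanishes away from $\del A'$.
\end{enumerate}
By taking complements, the analogous statement holds for $A\cup A'$.
\end{lem}
\begin{proof}
Moving $\del A$ to a parallel wall if necessary, we may assume that the two boundaries have no common component. Normalize $u,u'$ to vanish on them, and let $\delta$ be small. Round off the corner of the quadrant $\{u\leq\delta/2,\ u'\leq\delta/2\}$ inside the square $D=(\delta/4,3\delta/4)^2$. We obtain a convex region bounded by a smooth curve $\gamma$.

In Fermi coordinates along $\gamma$ the flat metric is $dr^2+(1+rk(s))^2ds^2$, where $k$ has compact support. Replace it by
$$dr^2+(1+rk(s)\zeta(r))^2ds^2,$$
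where $0\leq\zeta\leq1$ vanishes near $0$ and equals $1$ for $|r|\geq r_0$. For small $r_0$ this change is uniformly small and compactly supported in $D$. Pull it back by $(u,u')$.

Now $r$ is a collar near $\gamma$. It continues as $u-\delta/2$ along $\del A\cap A'$ and as $u'-\delta/2$ along $A\cap\del A'$, and its wall bounds $\widehat A$. The new curvature is supported in $D\setminus\gamma$ and defines a new tube. The new factors are orthogonal to every factor that was orthogonal to $u$ and $u'$. After shrinking, they are also orthogonal to $u$, to $u'$ and to each other.
\end{proof}

\begin{lem}\label{lem:domains}
Suppose that $X$ is closed and all cells have diameter less than $d$. Given a compact set $K$, finitely many applications of Lemma \ref{lem:round} produce a domain which contains $K$ in its interior and lies in the $2d$-neighborhood of $K$.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_m$ be the collars, vanishing on their walls, and let $\delta$ be small. Regard $|u_i|$ as infinite outside its domain. The interiors of the sets
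$$R_I=\bigcap_{i\in I}\{|u_i|\leq2\delta\}\cap\bigcap_{i\notin I}\{|u_i|\geq\delta\},\qquad I\subset\{1,\dots,m\},$$
cover $X$. Each component of $R_I$ retracts along the collars into the closure of a cell, so it has diameter less than $3d/2$. Add the parallel walls that appear in the formula and round the intersections. Keep the components which meet $K$, and round their union.
\end{proof}

\section{Cubical coordinates}\label{sec:grid}

\subsection{Complete systems}
By a \emph{polygon} we mean a Riemannian disc with geodesic sides and right angles which is flat near its boundary.

\begin{dfn}[Complete systems]
A system is \emph{complete} if each cell is a product of open intervals, triangles and pentagons, and the projections of the cells onto their polygons fit together into finitely many factors $\pi_\alpha$.
\end{dfn}

\begin{prop}\label{prop:complete}
If $M$ is closed and $TM\oplus\RR$ is a sum of line bundles, then $M$ has a split metric with a complete system.
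\end{prop}
\begin{proof}
We realize $M$ as a wall in a manifold of dimension $n+1$.

\textbf{Step 1: a flat thickening.} Let $W=M\times(-1,1)$, with second coordinate $t$. Then $TW$ is isomorphic to a sum $E$ of line bundles, each of which has a flat connection with holonomy in $\{\pm1\}$. The flat local sections foliate the total space of $E$. Along the zero section, the normal bundle of this foliation is $E\cong TW$.

The Gromov--Phillips theorem \cite{Gro86,Phi70} states that a bundle epimorphism from the tangent bundle of an open manifold onto the normal bundle of a foliation is homotopic to one induced by a map transverse to the foliation. Hence $W$ has local coordinates $x_1,\dots,x_{n+1}$ which are well defined up to sign. For the flat metric $\sum dx_i^2$, each set $\{|x_i|=a\}$ with $a>0$ is a wall.

\textbf{Step 2: a union of boxes.} Cover $M\times\{0\}$ by finitely many small open sets $U_j$. Choose coordinate fields $\xi_j=\pm\del/\del x_{i(j)}$ with $dt(\xi_j)>0$ near $\overline{U_j}$. A partition of unity combines them into a field $\xi$ with $dt(\xi)>0$ on some band $|t|\leq t_1<1/4$.

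Let $h\ll t_1$. Consider the finitely many points $c$ with all coordinates in $h\ZZ$ and $-1/2\leq t(c)\leq0$. Choose distinct numbers $\eps_c\in(0,h/4)$ such that $\eps_{c'}>\eps_c$ whenever $t(c')<t(c)$. Let $B_c$ be the closed coordinate cube with centre $c$ and half-side $h/2+\eps_c$. Within the band, the boundary of $\bigcup B_c$ lies in $|t|=O(h)$. Moreover,
\begin{equation}\label{eq:hidden}
\text{if a closed face of $B_c$ with outward normal $-\xi_j$ meets $U_j$, it lies in the interior of $B_{c-h\xi_j}$.}
\end{equation}

Take the system consisting of the walls which contain the faces of the $B_c$, and of the walls $|x_i|\in h(\ZZ+\frac12)$ which meet $|t|\leq3/4$. Each $B_c$ is a component of an intersection of domains. By Lemma \ref{lem:round} we round each $B_c$, and then round their union. Let $\Sigma$ be the part of the resulting boundary that lies in the band, and let $r$ be its collar.

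\textbf{Step 3: $\Sigma$ is diffeomorphic to $M$.} By Lemma \ref{lem:round}(2), at each point of $\Sigma$ the form $dr$ is a nonnegative combination of the outward conormals of faces passing close to that point. If the roundings are fine enough, \eqref{eq:hidden} gives $dr(\xi_j)\geq0$ wherever $\xi_j$ contributes to $\xi$. Thus $dr(\xi)\geq0$ on $\Sigma$. After adding a small multiple of $\nabla r$ near $\Sigma$, we have $dr(\xi)>0$ on $\Sigma$, and still $dt(\xi)>0$. Each flow line of $\xi$ starts inside the rounded union at $t=-t_1$, ends outside it at $t=t_1$, and crosses $\Sigma$ only outwards. So it crosses exactly once, and $\Sigma\cong M$.

\textbf{Step 4: completeness.} Before any rounding, the cells meeting the band are products of intervals. Just before each rounding, add the four parallel walls which bound the square $D$ in the proof of Lemma \ref{lem:round}. A parallel wall either cuts an interval in two or trims a flat rectangle from a side of a polygon, so cells remain products. The cells over $D$ are products of $D$ with cells of a fibre. The new wall cuts $D$ into a triangle and a pentagon, to which these cells project by $(u,u')$. Elsewhere it cuts an interval in two. Hence the cells meeting the band have the required form at every stage.

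The factors orthogonal to $\Sigma$ restrict to a system on $\Sigma$. Its cells are faces of cells of $W$, so it is complete.
\end{proof}

\subsection{The cubical metric}
Fix a complete system on $M$. Let $P_k$ consist of $k$ unit squares glued around a common vertex, its \emph{centre}. This is a right-angled $k$-gon with sides of length $2$. If $w$ is a flat coordinate at the centre, we take $z=w^{4/k}$ as a smooth coordinate there.

For each length $\ell$, choose a diffeomorphism $[0,\ell]\to[0,2]$ which commutes with the reflections and is isometric near the endpoints. For each polygon, choose a diffeomorphism onto $P_3$ or $P_5$ which near each side is the product of this map with the identity in the distance to the side. The products of these maps on the cells agree across the walls. They pull back the flat metrics to a metric $g_\square$ on $M$. Write $z_\alpha$ for the coordinate $z$ composed with $\pi_\alpha$. Then $g_\square$ is smooth and flat away from the \emph{axes} $A_\alpha=\{z_\alpha=0\}$.

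Each wall $H$ has a product neighborhood $N_H=H\times(-1,1)$ for $g_\square$, with second coordinate $u_H$. Removing the boundaries of all the $N_H$ cuts $M$ into open cubes $(-1,1)^n$. The coordinates of each cube are $n$ of the functions $u_H$. A \emph{tip} of $N_H$ is a point of $H\times\{\pm1\}$ at the centre of a polygon in which $u_H$ is a coordinate.

\begin{dfn}[Adapted charts and diagonal metrics]
A chart is \emph{adapted} if its coordinates are $\operatorname{Re}z_\alpha$ and $\operatorname{Im}z_\alpha$ for some of the indices $\alpha$ with $|z_\alpha|$ small, together with flat coordinates parallel to the edges of the cubes in the remaining directions. A smooth metric on $M$ is \emph{diagonal} if it has the form $\sum_HF_H^2\,du_H^2$ on every cube.
\end{dfn}

Adapted charts cover $M$. The coefficient $F_H$ of a diagonal metric extends smoothly to $H\times[-1,1]$ away from the tips.

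\section{Approximation by split metrics}\label{sec:approx}

\begin{prop}\label{prop:approx}
Suppose that the closed manifold $M$ has a split metric with a complete system. Then every metric on $M$ is approximated by split metrics whose systems contain $n$ walls with a common point.
\end{prop}

\subsection{Diagonalizing the metric}
The first lemma is a Nash--Kuiper corrugation. Compare the treatment of orthogonal nets in \cite{Gro86}.

\begin{lem}\label{lem:corr}
Let $G$ be a metric, let $x_1,\dots,x_n$ be coordinates on a chart, let $i\neq j$, and let $a$ be a smooth function with compact support in the chart. Then $G$ is approximated by metrics of the form $G+a\,dx_idx_j+p\,dx_i^2+p'dx_j^2$, where $p,p'$ have compact support in the chart.
\end{lem}
\begin{proof}
The function $a$ is a difference of two compactly supported squares, and we may replace $x_j$ by $-x_j$. So it suffices to raise $G(\del_i,\del_j)$ by $b^2$, where $b$ has compact support.

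Let $P$ be the plane orthogonal to all $\del_k$ with $k\neq i,j$. Let $m$ and $d$ be the orthogonal projections to $P$ of $(\del_i+\del_j)/2$ and $\del_j-\del_i$. They form a basis of $P$. Adding the same vector $w\in P$ to $\del_i$ and $\del_j$ does not change their products with the other $\del_k$, and it raises $G(\del_i,\del_j)$ by $|m+w|^2-|m|^2$. We therefore want $m+w$ to lie on the circle of radius $(|m|^2+b^2)^{1/2}$ in $P$.

Consider the arc of this circle which is cut off by the line $m+\RR d$ and lies on the side away from the origin. Along this arc the determinant of the new frame is at least that of the old one, and $m$ lies in the convex hull of the arc. The fundamental lemma of convex integration \cite[Chapter 17]{EM02} gives a smooth family of loops $w(x,s)$, $s\in\RR/\ZZ$, with mean zero and compact support in $x$, such that $m+w$ stays as close to the arc as we like. Put
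$$\Phi(x)=x+\frac1N\int_0^{N(x_i+x_j)}w(x,s)\,ds.$$
Up to errors $O(1/N)$, we have $\del_i\Phi=\del_i+w$, $\del_j\Phi=\del_j+w$, and $\del_k\Phi=\del_k$ otherwise. For large $N$, the map $\Phi$ is a local diffeomorphism close to the identity, hence a diffeomorphism. The metric $\Phi^*G$ is uniformly close to one of the required form.
\end{proof}

\begin{lem}\label{lem:diag}
Every metric on $M$ is approximated by diagonal metrics which, near each axis $A_\alpha$, restrict to $|dz_\alpha|^2$ on the planes of the factor $\pi_\alpha$.
\end{lem}
\begin{proof}
Use a partition of unity to write the metric as a finite sum of terms $a\,dx_idx_j$ in adapted charts. Remove the terms with $i\neq j$ one at a time by Lemma \ref{lem:corr}. The result is a sum of terms $a\,dx_i^2$. So the planes of each $\pi_\alpha$ are orthogonal to its fibres, and the only remaining terms $du_Hdu_{H'}$ with $H\neq H'$ involve two coordinates of the same polygon.

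Near $A_\alpha$ write points as $(z,y)$ with $y\in A_\alpha$. Let $S(y)$ be the matrix of the metric on the $z$-plane at $z=0$. Choose compactly supported diffeomorphisms $\phi_y$ of the unit disc, smooth in $y$ and equal to $S(y)^{-1/2}$ near $0$. Pull back the metric by $(z,y)\mapsto(\delta\phi_y(z/\delta),y)$. The derivatives of $\delta\phi_y$ in $y$ are $O(\delta)$. So, up to an error which tends to zero with $\delta$, this changes only the restriction of the metric to the $z$-planes, and makes it $|dz|^2$ along $A_\alpha$. A further small change makes it $|dz|^2$ near $A_\alpha$. Do this for each $\alpha$.

Since $|dz|^2$ is conformal to the flat metric of $P_k$, each remaining off-diagonal term is supported away from the axis of its own polygon. Remove these terms by Lemma \ref{lem:corr}, using flat coordinates on that polygon.
\end{proof}

\subsection{Averaging}

\begin{lem}\label{lem:avg}
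Let $G=\sum F_H^2du_H^2$ and $G_j=\sum(q_{H,j}F_H)^2du_H^2$, $j\geq1$, be diagonal metrics. Suppose that the $q_{H,j}$ are bounded below by a positive constant and equal $1$ on a fixed neighborhood of the tips. Suppose also that the functions
$$\int_a^b(q_{H,j}-1)\,du_H,\qquad -1\leq a\leq b\leq1,$$
tend to zero in $C^1(H)$, uniformly in $a$ and $b$. Then $G$ is approximated by the $G_j$.
\end{lem}
\begin{proof}
Let $\psi_H^\pm$ be the primitive of $q_{H,j}-1$ in $u_H$ which vanishes at $u_H=\pm1$. Let $\theta$ be a fixed function equal to $0$ near $-1$ and to $1$ near $1$. Put $\psi_H=\theta(u_H)\psi_H^++(1-\theta(u_H))\psi_H^-$. It vanishes on $H\times\{\pm1\}$ and on a fixed neighborhood of the tips. Hence the maps $u_H\mapsto u_H+\psi_H$ on the cubes define a Lipschitz map $\Phi_j\colon M\to M$, and $\Phi_j$ tends uniformly to the identity.

Take a finite adapted atlas which uses $z_\alpha$ only where $\Phi_j$ does not move $z_\alpha$. In these charts $D\Phi_j$ is, up to an error tending uniformly to zero, the diagonal matrix with entries $q_{H,j}$ in the flat directions and $1$ in the others. Its symmetric part is uniformly positive, so $\Phi_j$ is locally injective, and it is a homeomorphism for large $j$. The same description shows that $\Phi_j^*G/G_j\to1$ uniformly.
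\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
By Lemma \ref{lem:diag} we may start from a diagonal metric $G=\sum F_H^2du_H^2$ as in that lemma. Choose a small constant $\lambda>0$. On each polygon choose a smooth metric $\kappa^2g_\square$ which is $|dz|^2$ near the centre and has $\kappa=\lambda$ outside a small disc. Use $\lambda^2g_\square$ on the intervals. We obtain a split diagonal metric $\sum B_H^2du_H^2$, and we can arrange that $f_H=F_H-B_H$ is nonnegative. It vanishes near the tips.

By Lemma \ref{lem:avg}, multiplying $f_H$ by a cutoff in $u_H$ that tends to $1$ on $(-1,1)$ gives an approximation of $G$. So we may assume that all the $f_H$ are supported in $|u_H|\leq1-\omega$ for some $\omega>0$, and we regard them as functions on $M$.

\textbf{Step 1: making levels into walls.} Let $C\subset(-1,1)$ be a finite symmetric set and let $\delta$ be small. Choose an even cutoff $\zeta$ which vanishes near $C$ and equals $1$ outside the $\delta$-neighborhood of $C$. Choose a smooth map $\sigma$ which moves points by at most $\delta$, is locally constant near $C$, and is the identity outside the same neighborhood. On each square of each polygon, with coordinates $(u,v)\in[0,1]^2$, replace $\kappa^2(du^2+dv^2)$ by
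$$\big(\lambda+\zeta(u)(\kappa(u,\sigma(v))-\lambda)\big)^2du^2+\big(\lambda+\zeta(v)(\kappa(\sigma(u),v)-\lambda)\big)^2dv^2 .$$
This gives a split metric $g^C$ in which every level $u_H=c$ with $c\in C$ is a wall, with collar $\lambda u_H$. For small $\delta$ it is uniformly close to $\sum(B_H^C)^2du_H^2$, where $B_H^C=\lambda+\zeta(u_H)(B_H-\lambda)$.

\textbf{Step 2: a coarse family of walls.} Fix a small $a>0$. Take $C_1\ni0$ so fine that each $f_H$ varies by less than $a$ over distances up to ten times the largest diameter of a cell. Here distances are measured with $G$. Apply Step 1 to $C_1$ with a small $\delta_1$.

Choose an even cutoff $\eta$ supported in $|u|\leq1-\omega/2$ which vanishes on the closed $\delta_1$-neighborhood of $C_1$. We require $\eta=1$ on the part of $|u|\leq1-\omega$ that lies outside the $2\delta_1$-neighborhood of $C_1$. Put
$$G_1=\sum\big(B_H^{C_1}+\eta(u_H)f_H\big)^2du_H^2 .$$
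The ratios of the coefficients of $G_1$ and $G$ are bounded in $C^1$ along $H$. They equal $1$ outside a set of values of $u_H$ of length $O(\delta_1)$. By Lemma \ref{lem:avg}, $G_1$ is as close to $G$ as we like when $\delta_1$ is small. Fix $\delta_1$.

\textbf{Step 3: step functions.} Apply the construction of Lemma \ref{lem:domains} to the system of $g^{C_1}$ and to each nonempty set $\{f_H\geq la\}$, $l\geq1$. We obtain domains $\Omega_{H,l}$ with
$$\{f_H\geq la\}\subset\operatorname{int}\Omega_{H,l}\subset\Omega_{H,l}\subset\{f_H>(l-1)a\}.$$
We may assume that their boundaries are distinct walls, with collars $r_{H,l}$. Let $\beta$ be the total change of metric made by the roundings. It is as small as we like.

Let $\chi_{H,l}$ be a smoothing of the indicator function of $\Omega_{H,l}$ which changes only within a thin collar, as a function of $r_{H,l}$. Then $|a\sum_l\chi_{H,l}-f_H|\leq a$. So the metric
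$$G_2=\sum\Big(B_H^{C_1}+a\,\eta(u_H)\sum_l\chi_{H,l}\Big)^2du_H^2$$
is within a factor $1+O(a)$ of $G_1$, with a constant independent of $C_1$ and $\delta_1$.

By Lemma \ref{lem:round}, the tensor $\beta$ and the functions $r_{H,l}$ and $\chi_{H,l}$ are expressed entirely through the collars of the levels in $C_1$. In particular, they do not involve $u_H$ at any level where $\eta(u_H)>0$.

\textbf{Step 4: inserting slabs.} Let $s$ be small and let $C_2=\{c\in s\ZZ:\eta(c)>0\}$. Form $g^{C_1\cup C_2}$ by keeping the choices already made near $C_1$ and using $\delta_2\ll s$ near $C_2$. By the last paragraph of Step 3, $g^{C_1\cup C_2}+\beta$ is split. Its system contains the collars $r_{H,l}$ and the collars of the levels in $C_2$.

In the collar of each $c\in C_2$ choose nonnegative bump functions $b_{c,l}$, one for each $l$, with disjoint supports and with $\int b_{c,l}=s\,a\,\eta(c)$. Put
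$$e_H=\sum_{c,l}b_{c,l}(u_H)\chi_{H,l},\qquad g'=g^{C_1\cup C_2}+\beta+\sum_H\big((\lambda+e_H)^2-\lambda^2\big)du_H^2 .$$

The metric $g'$ is split. Indeed, where $\chi_{H,l}$ is locally constant, the term containing $b_{c,l}$ only reparametrizes a one-dimensional factor. Where it is not, this term changes the flat metric of the $(u_H,r_{H,l})$-plane into
$$\big(\lambda+b_{c,l}(u_H)\chi_{H,l}(r_{H,l})\big)^2du_H^2+dr_{H,l}^2,$$
whose curvature has compact support. The new tubes are pairwise orthogonal, because they are either disjoint or built from distinct members of a system. For the same reason they are orthogonal to the old tubes and to thin collars of the walls $u_H=0$. These remain walls, and $n$ of them meet at the centre of each cube.

Finally, $g'$ is uniformly close to $G_3=\sum(B_H^{C_1\cup C_2}+e_H)^2du_H^2$. The coefficients of $G_3$ and $G_2$ differ by
$$\big(B_H^{C_1\cup C_2}-B_H^{C_1}\big)+\sum_l\Big(\sum_cb_{c,l}-a\eta\Big)\chi_{H,l}.$$
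Divide by the fixed smooth coefficient of $G_2$, integrate over an interval in $u_H$, and differentiate at most once along $H$. The first term contributes $O(\delta_2/s)$. The second contributes the error in a Riemann sum of mesh $s$. By Lemma \ref{lem:avg}, $G_2$ is approximated by the metrics $G_3$ as $s\to0$ and $\delta_2/s\to0$. This proves the proposition. \qed

\section{Construction of the metric}\label{sec:construction}

\subsection{Weak caps}
Along a geodesic of a surface, we write an orthogonal Jacobi field as $y$ times a parallel unit normal. The following proposition is proved in Appendix \ref{app}.

\begin{prop}\label{prop:cap}
For every sufficiently small $\tau\neq0$ there are $R>3$ and a smooth rotationally symmetric metric on the plane with the following properties. Here $2\pi\rho$ is the length of a parallel circle.
\begin{enumerate}
\item On $\{\rho\geq2\}$ the metric is the flat cone $(1+\tau)^2d\rho^2+\rho^2d\theta^2$. There is a $(1+O(|\tau|))$-bi-Lipschitz homeomorphism onto the whole cone which is the identity on $\{\rho\geq3\}$.
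\item If $\tau<0$, the curvature is negative for $0<\rho<2$. If $\tau>0$, it is positive for $0<\rho<1$ and negative for $1<\rho<2$, and the \emph{neck} $\{\rho=1\}$ is a geodesic.
\item For each nonzero vector $v$ not tangent to the neck, there is a quadratic form $q_v(y,y')$ of signature $(1,1)$, continuous in $v$. It equals $yy'$ unless $v$ is based in $\{\rho<R\}$ and its geodesic crosses the neck.
\item The form $q$ is nondecreasing along Jacobi fields. If it is constant from some moment until the geodesic leaves $\{\rho\leq R\}$, or forever if the geodesic does not leave, then $y'=0$ during that time.
\end{enumerate}
\end{prop}

\begin{dfn}[Capped metrics]
A \emph{weak cap} is a rescaled copy of the disc $\{\rho<2R\}$. Its \emph{core} is $\{\rho<2\}$ and its \emph{lens} is $\{\rho\leq R\}$. A metric is \emph{capped} if it has a system whose tubes are all weak caps. We use the words core, lens and neck also for their preimages in $M$, and write $M_0$ for the complement of the lenses.
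\end{dfn}

\begin{rmk}
The open set $M_0$ is flat. It is connected if $M$ is, because a path can be moved off the codimension two sets $\{\rho=0\}$ and then pushed radially out of each lens. By orthogonality, pushing out of one lens does not change the projections to the other caps.
\end{rmk}

\begin{dfn}[Rank]
For a nonzero vector $x=(p,v)$, let $N_T(x)$ be the space of vectors in $T_pM$ whose parallel translates form a Jacobi field along the initial segment of length $T$ of the geodesic of $x$. Put $N(x)=\bigcap_{T>0}N_T(x)$. The \emph{rank} of $x$ is $\dim N(x)$.
\end{dfn}

\subsection{Inserting the caps}

\begin{prop}\label{prop:capped}
A split metric on a closed manifold whose system contains $n$ walls with a common point is approximated by capped metrics with the following properties:
\begin{enumerate}
\item[(H1)] the closure of the holonomy group of $M_0$ acts transitively on unit vectors;
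\item[(H2)] some vector based in $M_0$ has rank one.
\end{enumerate}
\end{prop}
\begin{proof}
In the base of each tube, choose a compact region with piecewise geodesic boundary whose interior contains the support of the curvature. Triangulate it by small geodesic triangles with angles bounded below. Replace each triangle by the Euclidean triangle with the same side lengths. This changes nothing near the boundary. As the mesh tends to zero, the bi-Lipschitz distortion tends to $1$ and the cone angles tend to $2\pi$.

Let $u_1,\dots,u_n$ be the collars of the $n$ given walls, vanishing on those walls. Near the common point $p$ they are Euclidean coordinates, and no tube passes there. Let $\delta$ be small. For $i=1,\dots,n-1$, take a square in the $(u_i,u_{i+1})$-plane with centre $(i\delta,i\delta)$, with sides parallel to the axes and much shorter than $\delta$. Replace it by a rhombus with the same side length whose angles are close to $\pi/2$ and are irrational multiples of $\pi$. This gives $n-1$ further tubes. Consecutive ones are disjoint, and they are orthogonal to each other and to the old tubes.

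Now replace each cone point in the base of each tube by a weak cap with the same cone angle, scaled down so that the caps in each base are disjoint. Each base has been changed by a homeomorphism which is almost isometric, and is isometric outside a compact set. The products of the new bases with the old flat factors are charts of a smooth capped manifold, which is as close to the original one as we like.

Consider a loop at $p$ in the $(u_i,u_{i+1})$-plane which goes around one vertex of the rhombus. It lies in $M_0$, and its holonomy is an irrational rotation of that plane. These rotations generate a dense subgroup of $SO(n)$. This gives (H1).

For (H2), start with the line $u_1=\dots=u_n$. For $i=1,\dots,n-1$ in turn, translate the coordinates $u_{i+1},\dots,u_n$ by a common small amount, so that the geodesic just enters the core at an outermost vertex of the $i$-th rhombus. This does not disturb the earlier passages, and the deflections can be made arbitrarily small. So all the coordinates of the velocity $v$ stay nonzero. A parallel Jacobi field $w$ must have $(w_i,w_{i+1})$ proportional to $(v_i,v_{i+1})$ in the $i$-th core, and both pairs are then rotated by the same angle. By induction on $i$, the field $w$ is proportional to $v$.
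\end{proof}

\section{The Bernoulli property of the geodesic flow}\label{sec:bernoulli}

\begin{thm}\label{thm:criterion}
Let $M$ be a closed connected manifold of dimension $n\geq2$ with a capped metric satisfying (H1) and (H2). Then its geodesic flow is Bernoulli and has nonzero transverse Lyapunov exponents almost everywhere.
\end{thm}

We work with all nonzero vectors in $TM$, and ``almost every'' refers to Lebesgue measure. Statements about the unit tangent bundle extend by scaling. Tangent vectors to $TM$ are identified with Jacobi fields $\xi=(J,J')$. A subscript $\alpha$ denotes the component in the plane of the $\alpha$-th cap.

\subsection{A monotone quadratic form}
Call a vector $(p,v)$ \emph{degenerate} if, for some $\alpha$, the point $p$ lies in the lens and $v_\alpha$ is zero or tangent to the neck. Degenerate vectors form a closed invariant null set. Let $\cN$ be its complement. Following \cite[Section 5]{BG94}, we define on $\cN$ the form
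$$Q(\xi)=\langle J,J'\rangle+\sum_\alpha\big(q_{v_\alpha}(y_\alpha,y_\alpha')-y_\alpha y_\alpha'\big).$$
The sum is over the lenses containing $p$, and $y_\alpha$ is the component of $J_\alpha$ orthogonal to $v_\alpha$. Proposition \ref{prop:cap} and the local product structure give two properties.
\begin{itemize}
\item[(Q1)] $Q$ is continuous, has signature $(n,n)$, and is nondecreasing along the flow. If $Q(D\varphi_t\xi)$ is constant for $t\geq0$, then $J$ is parallel for $t\geq0$.
\item[(Q2)] Fix $x=(p,v)\in\cN$, and let $\flat$ denote the component orthogonal to the planes of all lenses containing $p$. Near $x$, the form $Q$ is the direct sum of $\langle J_\flat,J_\flat'\rangle$ and a form in the other components. For small $t_0>0$ we have, near $x$,
$$Q(D\varphi_{t_0}\xi)\geq Q(\xi)+t_0|J'_\flat|^2,\qquad Q(D\varphi_{-t_0}\xi)\leq Q(\xi)-t_0|J'_\flat|^2 .$$
\end{itemize}

For $x\in\cN$, a vector $w$ lies in $N(x)$ exactly when, under forward parallel transport, $w_\alpha$ is proportional to $v_\alpha$ in every core that the geodesic meets. The space $N_T(x)$ is the kernel of the nonnegative form $w\mapsto\int|J'|^2$, where $J(0)=w$, $J'(0)=0$, and the integral is over the segment of length $T$. This form depends smoothly on $x$. So the rank is upper semicontinuous, and the set $\cR$ of rank one vectors in $\cN$ is open. It is nonempty by (H2).

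The rank is nondecreasing along orbits, so $\varphi_{-t}\cR\subset\cR$ for $t\geq0$. Since the flow preserves measure, the rank is constant along almost every orbit. On such an orbit, the vectors of $N(x)$ define parallel Jacobi fields for all time.

\begin{lem}\label{lem:exp}
For almost every $x$ of rank $k$, the unstable and stable spaces $E^u(x)$ and $E^s(x)$ have dimension $n-k$. The form $Q$ is positive definite on $E^u(x)$ and negative definite on $E^s(x)$. Both spaces are $Q$-orthogonal to the Jacobi fields $w(t)$ and $tw(t)$ with $w\in N(x)$.
\end{lem}
\begin{proof}
This is Wojtkowski's argument \cite{Woj85}. Let $E(x)$ be the space of Jacobi fields which are everywhere orthogonal to the parallel translates of $N(x)$. It is an invariant symplectic complement of the span of the fields $w(t)$ and $tw(t)$, which have zero exponents. These fields have $y_\alpha=0$ whenever $q_{v_\alpha}$ differs from $yy'$. So they are $Q$-orthogonal to $E(x)$, and $Q$ has signature $(n-k,n-k)$ on $E(x)$.

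By (Q1) there is $T$ such that $Q\circ D\varphi_T-Q$ is positive definite on $E(x)$. Almost every $x$ lies in a set on which, for fixed $T$ and $c>0$, we have $Q(D\varphi_T\xi)\geq Q(\xi)+c|\xi|^2$ for $\xi\in E$, and $|Q|\leq c^{-1}|\cdot|^2$. Almost every point of such a set returns to it with positive frequency in both time directions. So every $\xi\in E(x)$ with $Q(\xi)>0$ grows exponentially, and there are at least $n-k$ positive exponents. By symplecticity there are exactly $n-k$ of each sign. For $\xi\in E^s(x)\setminus0$, the value $Q(D\varphi_t\xi)$ increases to $0$ along the returns, strictly at first, so $Q(\xi)<0$. The argument for $E^u$ is symmetric.
\end{proof}

\subsection{Stable and unstable manifolds}
We use the stable manifold theorem and absolute continuity from Pesin theory \cite{Pes77,BP07}. Absolute continuity is needed in two forms.
\begin{itemize}
\item A set of full measure has full leaf measure in $W^u(x)$ for almost every $x$.
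\item Up to a null set, no hyperbolic vector has a weak stable manifold which crosses a given smooth disc transversally at a point of a given null subset of that disc.
\end{itemize}
By the first form and Hopf's argument, an invariant function is almost everywhere constant on almost every unstable manifold.

For almost every $z\in\cR$, the weak stable and weak unstable manifolds $W^{cs}(z)$ and $W^{cu}(z)$ have dimension $n$. The completeness argument in the next lemma is adapted from \cite[Section 4]{KB94}.

\begin{lem}\label{lem:leaves}
Almost every $z\in\cR$ has the following properties, together with their time reversals for $W^{cu}(z)$.
\begin{enumerate}
\item $W^{cs}(z)$ lies in every open set $O\ni z$ with $\varphi_{-t}O\subset O$ for $t\geq0$. In particular it lies in $\cR$.
\item $Q\leq0$ on the tangent spaces of $W^{cs}(z)$.
\item If a path of finite length in $W^{cs}(z)$ converges to a point of $\cN$, then it converges in the topology of $W^{cs}(z)$.
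\end{enumerate}
We call such vectors \emph{good}.
\end{lem}
\begin{proof}
We may assume that $z$ is recurrent. Then the forward orbit of every point of $W^{cs}(z)$ accumulates at $z$, which gives (1). A vector $\xi$ tangent to $W^s(z)$ is contracted to zero, so $Q(D\varphi_t\xi)\to0$ along the returns to $z$. Hence $Q(\xi)\leq0$. Adding a multiple of the flow direction does not change $Q(\xi)$. This gives (2).

For (3), write the path as $\varphi_{\theta(s)}\sigma(s)$ with $\sigma\colon[0,1)\to W^s(z)$. The derivative of $\theta$ is given by the contact form, so $\theta$ converges and $\sigma$ has finite length. It suffices to treat $\sigma$.

By Lemma \ref{lem:exp} and Pesin theory, there are $c,\delta>0$ and times $t_j\to\infty$ such that $-Q\geq c^2|\cdot|^2$ on the tangent spaces of the closed disc $D_j$ of radius $\delta$ about $\varphi_{t_j}z$ in its stable manifold. Suppose that $\sigma$ has no limit in $W^s(z)$, and fix $a<1$. For large $j$ the arc $\varphi_{t_j}\sigma[0,a]$ lies in the concentric disc of radius $\delta/2$. The rest of $\varphi_{t_j}\sigma$ must leave $D_j$, since otherwise $\sigma$ would converge. By monotonicity of $Q$,
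$$\int_a^1\sqrt{-Q(\sigma')}\geq\int_a^1\sqrt{-Q(D\varphi_{t_j}\sigma')}\geq c\delta/2 .$$
But the left side tends to zero as $a\to1$, because $Q$ is bounded near the limit point of $\sigma$.
\end{proof}

\begin{lem}\label{lem:hit}
Let $x\in\cN$, and work in a chart centred at $x$. Let $\widetilde Q$ be a continuous form of signature $(n,n)$ near $x$ which is nonpositive on the weak stable manifolds of good vectors. Let $Y$ be a smooth $n$-disc through $x$ with $\widetilde Q$ positive definite on $T_xY$. Then there is $C$ such that, for all good $z$ near $x$ and all small $e$, the manifold $W^{cs}(z)$ meets the translate $Y+e$ transversally within distance $C(|z|+|e|)$ of $x$. The same holds for $W^{cu}$ with the signs reversed.
\end{lem}
\begin{proof}
Choose linear coordinates $(a,b)\in\RR^n\times\RR^n$ such that $\widetilde Q=|a|^2-|b|^2$ at $x$ and $T_xY=\{b=0\}$. Near $x$ we have $|da|\leq2|db|$ on $W^{cs}(z)$. By Lemma \ref{lem:leaves}(3), straight segments in the $b$-space lift to $W^{cs}(z)$. So $W^{cs}(z)$ contains a $2$-Lipschitz graph through $z$ over a ball in the $b$-space whose radius does not depend on $z$. Near $x$ the disc $Y$ is a $\frac14$-Lipschitz graph over the $a$-space. The contraction principle gives the intersection point and the estimate.
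\end{proof}

We apply this lemma to the following discs. Let $x$ be a typical vector of rank $k$, and choose $T$ with $N_T(x)=N(x)$. Almost every $y\in W^u_{\rm loc}(x)$ has rank $k$. By semicontinuity, $N_T$ has dimension exactly $k$ at all points of $W^u_{\rm loc}(x)$ near $x$. Thus $N_T$ is a smooth bundle there, and it agrees with $N$ at almost every point. So
\begin{equation}\label{eq:Y}
Y(x)=\{(p,v+w):\ (p,v)\in W^u_{\rm loc}(x)\text{ near }x,\ w\in N_T(p,v)\text{ small}\}
\end{equation}
is a smooth $n$-disc. Its tangent space at $x$ is spanned by $E^u(x)$ and the fields $tw(t)$ with $w\in N(x)$. By Lemma \ref{lem:exp}, the form $Q\circ D\varphi_1$ is positive definite on this space. Hence Lemma \ref{lem:hit} shows that
\begin{equation}\label{eq:meet}
W^{cs}(z)\text{ meets }Y(x)\text{ transversally for all good }z\text{ near }x.
\end{equation}

\subsection{Ergodicity on the rank one set}
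Let $F$ be a closed subset of a manifold. A covector $\nu$ at $x\in F$ is an \emph{exterior normal} if, in a chart, $\nu(y-x)\leq C|y-x|^2$ for all $y\in F$ near $x$. Bony's theorem \cite{Bon69} states that $F$ is invariant under any smooth vector field which is annihilated by all of its exterior normals.

\begin{prop}\label{prop:erg}
The set $\cR$ is dense in $\cN$, and the geodesic flow is ergodic on the unit vectors of $\cR$.
\end{prop}
\begin{proof}
Let $x_0\in\cR$ be typical. Then $Y(x_0)$ consists of multiples of vectors in $W^u_{\rm loc}(x_0)$. So almost every point of $Y(x_0)$ has the same Birkhoff averages of continuous functions as $x_0$, after normalizing the speed. By \eqref{eq:meet} and absolute continuity, the same is true of almost every point in some neighborhood $U\subset\cR$ of $x_0$.

Let $O$ be the orbit of $U$ under the flow and under scaling. Almost every point of $O$ is good and has these same averages. It suffices to prove that $O$ is dense in $\cN$, since then any two such sets intersect. Let $F$ be the closure of $O$ in $\cN$.

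Let $\nu(\xi)=\langle a,J\rangle+\langle b,J'\rangle$ be an exterior normal to $F$ at $x$. We claim that $a_\flat=0$, in the notation of (Q2). Put $Q^\pm=Q\pm t_0|J'_\flat|^2$. By (Q2) and Lemma \ref{lem:leaves}, near $x$ we have $Q^+\leq0$ on the weak stable manifolds of good vectors, and $Q^-\geq0$ on their weak unstable manifolds.

Suppose that the dual form of $Q^+$ is negative at $\nu$. Then $\ker\nu$ contains an $n$-plane $Y$ on which $Q^+$ is positive definite. Take $e$ with $\nu(e)=1$, a small $t>0$, and a good $z\in O$ within distance $t$ of $x$. By Lemma \ref{lem:hit}, $W^{cs}(z)$ meets $Y+te$ at a point $y$ with $|y-x|=O(t)$. We have $\nu(y-x)=t$, and $y\in O$ by Lemma \ref{lem:leaves}(1). For small $t$ this contradicts the definition of an exterior normal. Hence $(Q^+)^*(\nu)\geq0$. In the same way $(Q^-)^*(\nu)\leq0$. The dual of $\langle J,J'\rangle+t|J'|^2$ is $4\langle a,b\rangle-4t|a|^2$, so
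$$0\leq(Q^+)^*(\nu)-(Q^-)^*(\nu)=-8t_0|a_\flat|^2 .$$
This proves the claim.

By Bony's theorem, $F$ is invariant under parallel transport in directions orthogonal to the planes of all lenses containing the footpoint. In particular it is invariant under parallel transport in $M_0$. Exterior normals also annihilate the geodesic spray. Subtracting the transport in the remaining directions, we see that $F$ is invariant under the following motion. We follow the geodesic flow in the caps whose lenses contain the footpoint, keep the other factors fixed, and stop each cap just after the footpoint has left its lens.

By orthogonality, this motion enters no new lens. It therefore takes every vector of $\cN$ to a vector based in $M_0$, apart from a nowhere dense set of vectors asymptotic to a neck. Starting from $O$, we find that $F$ contains a vector based in $M_0$. By (H1) and the connectedness of $M_0$, it contains all nonzero vectors based in $M_0$. Running the motion backwards gives $F=\cN$.
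\end{proof}

\subsection{Vectors of higher rank}
The next proof changes the relative speeds of parts of a geodesic. This idea comes from Sim\'anyi's weak ball-avoiding theorem \cite{Sim92}.

\begin{lem}\label{lem:planes}
For almost every $x=(p,v)$ of rank at least two, no vector of $N(x)$ belongs to $\cR$.
\end{lem}
\begin{proof}
\textbf{Step 1: developing a plane.} Let $|v|=1$, and let $w\in N(x)$ be a unit vector orthogonal to $v$. On each core we consider, besides the true metric, the cone metric which extends the flat metric outside the core.

We develop the plane spanned by $v$ and $w$ into $M$, as a continuous map $P(t,s)$ with $P(0,0)=p$, $\del_tP=v$ and $\del_sP=w$ at the origin. The rule is as follows. In each local product decomposition, the flat component of $P$ is affine. Its component in a cap is of one of two kinds:
\begin{itemize}
\item a geodesic of the true metric composed with an affine function;
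\item an affine map of rank two into the cone.
\end{itemize}
Each component is $1$-Lipschitz for the corresponding metric. The rule determines $P$ along each ray from the origin, until a component of rank two reaches the vertex of its cone. We call such a point of the $(t,s)$-plane \emph{singular}. Thus $P$ is defined on an open star-shaped set, bounded along rays by the singular points.

Call a ray \emph{bad} if a component of rank two enters a core along it. Until that happens, the ray is mapped to a geodesic along which $\del_tP$ and $\del_sP$ are parallel Jacobi fields. So the ray $s=\eps t$, $t\geq0$, is bad exactly when $w\notin N(p,v+\eps w)$. For typical $x$, neither half of the $t$-axis is bad.

If there is no singular point, then no ray is bad, because a component of rank two inside a core could be followed to the vertex. In that case every nonzero vector in the span of $v$ and $w$ has rank at least two. Since $\cR$ is open, it suffices to show that almost every pair $(x,w)$ has no singular point.

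\textbf{Step 2: a singular point produces many bad rays.} Parallel transport defines a measure preserving flow on the pairs $(x,w)$. Suppose that the pairs with a singular point have positive measure. Replacing $w$ by $-w$ if necessary, we find $D$ and a set $\mathcal A$ of positive measure whose pairs have a singular point with $s>0$ within distance $D$ of the origin. By the ergodic theorem, almost every pair in $\mathcal A$ returns to $\mathcal A$ at some time $T'\in[T,2T]$, for every large $T$. Fix such a pair.

For large $T$, the triangle $\{0\leq s\leq(2D/T)t,\ t\leq3T\}$ contains a singular point. Otherwise $P$ would be defined on all of it. It would then extend the development centred at $(T',0)$ up to and including the singular point of that development.

Choose a singular point $(t_*,s_*)$ of least slope in the triangle. Then $P$ is defined on the part of the triangle of smaller slope. Let $r>0$ be the least radius of a core in its cone metric. Points of this part within distance less than $r$ of $(t_*,s_*)$ are mapped into a core by a component of rank two. The $t$-axis is not bad, so $s_*\geq r$. The rays through the points $(t_*,s)$ with $s_*-r<s<s_*$ are all bad. Their slopes fill an interval of length at least $r/(3T)$ inside $(0,2D/T)$. Hence
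\begin{equation}\label{eq:porous}
\text{the bad slopes have positive lower density at }0^+.
\end{equation}

\textbf{Step 3: a contradiction.} Cover the vectors of rank at least two by countably many bounded measurable sets $Z$ of the following kind. On $Z$ we have $N=N_T$ for a fixed $T$, the rank is constant, and $N(x)\cap v^\perp$ has an orthonormal frame which extends smoothly to a neighborhood of $\overline Z$. Such frames are obtained from a nonvanishing maximal minor of the form defining $N_T$. By Fubini's theorem, there are such a set $Z$ and a constant combination $w(x)$ of its frame for which \eqref{eq:porous} holds on a subset of $Z$ of positive measure.

Put $x_\eps=(p,v+\eps w(x))$. Almost every geodesic is nowhere tangent to the boundary of a core. For such a geodesic, $w(x)\in N_T(x_\eps)$ for all small $\eps$. If a small $\eps$ gives a bad ray, then $w(x)\notin N(x_\eps)$, and so $x_\eps\notin Z$. By \eqref{eq:porous} and Fatou's lemma,
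$$\liminf_{\delta\to0}\frac1\delta\int_0^\delta\operatorname{vol}\{x\in Z:x_\eps\notin Z\}\,d\eps>0 .$$
But the maps $x\mapsto x_\eps$ tend to the identity in $C^1$, so the integrand tends to zero with $\eps$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that the vectors of rank at least two have positive measure, and let $x$ be a typical one. By absolute continuity, Lemma \ref{lem:planes} applies to almost every point of $W^u_{\rm loc}(x)$. So a dense subset of the disc $Y(x)$ in \eqref{eq:Y} lies outside $\cR$. Since $\cR$ is open, all of $Y(x)$ does.

By Proposition \ref{prop:erg} there are good vectors $z$ arbitrarily close to $x$. By \eqref{eq:meet}, $W^{cs}(z)$ meets $Y(x)$. This contradicts $W^{cs}(z)\subset\cR$.

Hence $\cR$ has full measure. The flow is ergodic by Proposition \ref{prop:erg}, and its transverse exponents are nonzero by Lemma \ref{lem:exp}. A contact flow is Bernoulli on every ergodic component with nonzero transverse exponents \cite[Theorem 3.6]{KB94}.
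\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $g$ is smooth. By Propositions \ref{prop:complete}, \ref{prop:approx} and \ref{prop:capped}, $(M,g)$ is approximated by capped manifolds satisfying (H1) and (H2). Theorem \ref{thm:criterion} applies to each of them. By Fact \ref{fact:smooth}, $M$ admits diffeomorphisms onto them with bi-Lipschitz constants arbitrarily close to $1$. Let $g'$ be the pullback of the capped metric by such a diffeomorphism. \qed

\appendix
\section{Existence of weak caps}\label{app}

We prove Proposition \ref{prop:cap}. The metric $(1+m(\rho))^2d\rho^2+\rho^2d\theta^2$ has curvature
$$K=\frac{m'}{\rho(1+m)^3}.$$
Let $m_1$ be a smooth even function with $m_1(0)=0$, $m_1'>0$ on $(0,1)$, and $m_1=1$ on $[1,\infty)$. Let $m_2=\beta(\rho)|\rho-1|^{-2/3}$. Here the smooth function $\beta$ vanishes near $0$ and on $[2,\infty)$, equals $1$ near $1$, is nondecreasing on $(0,1)$, and is positive and nonincreasing on $(1,2)$. Put
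$$m(\rho)=\tau m_1(\rho/2)\quad\text{if }\tau<0,\qquad m=\tau(m_1+\kappa m_2)\quad\text{if }\tau>0,$$
where the constant $\kappa>0$ is chosen below, independently of $\tau$.

\textbf{Properties (1) and (2).} For $\tau>0$, use the coordinate $w=(\rho-1)^{1/3}$ near $\rho=1$. There
$$(1+m)\,d\rho=\big(3w^2(1+\tau m_1)+3\tau\kappa\big)\,dw,$$
so the metric is smooth and the neck is a geodesic. The formula for $K$ gives the rest of (2).

The distance from the centre is $s(\rho)=\int_0^\rho(1+m)$. We have $s(\rho)/\rho=1+O(|\tau|)$ uniformly, and $s(\rho)-(1+\tau)\rho$ is a constant of size $O(|\tau|)$ for $\rho\geq2$. Map radial arclength to radial arclength on the cone, absorbing this constant on $2\leq\rho\leq3$. This proves (1).

If $\tau<0$, then $K\leq0$, and (3) and (4) hold with $q=yy'$ because $(yy')'=(y')^2-Ky^2$. From now on $\tau>0$.

\textbf{The angle swept by a geodesic.} A unit speed geodesic with Clairaut constant $c$ meets the disc $\{\rho<1\}$ exactly when $|c|<1$, and then it crosses the neck twice. For $0<c<1$ and $L\geq1$, the angle that it sweeps inside $\{\rho\leq L\}$ is
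$$\Theta_L(c)=2\int_c^L\frac{(1+m)\,c\,d\rho}{\rho\sqrt{\rho^2-c^2}} .$$
For $R\geq2$ this gives
$$\Theta_R=\pi-2(1+\tau)\arcsin(c/R)+\tau(I_1+\kappa I_2),\qquad I_j(c)=2\int_c^\infty\frac{m_j\,c\,d\rho}{\rho\sqrt{\rho^2-c^2}} .$$
Substituting $\rho=cu$ and differentiating, we find
$$I_1'(c)=2\int_c^1\frac{m_1'(\rho)\,d\rho}{\sqrt{\rho^2-c^2}},$$
which is continuous and positive on $[0,1)$.

The derivative $I_2'$ is bounded on compact subsets of $[0,1)$. For $c$ near $1$, substituting $\rho=c+(1-c)u$ gives
$$I_2(c)=(1-c)^{-1/6}\int_0^\infty b(c,\rho)\,|u-1|^{-2/3}u^{-1/2}\,du,\qquad b=\frac{2c\,\beta(\rho)}{\rho\sqrt{\rho+c}} .$$
The integral tends to a positive limit as $c\to1$. Its derivative is $O((1-c)^{-5/6})$, since $b$ vanishes for $u>2/(1-c)$ when $c$ is near $1$, up to a constant factor in this bound. Thus $I_2'(c)\sim C(1-c)^{-7/6}$ with $C>0$.

We can therefore fix $\kappa$ so small that $I_1'+\kappa I_2'$ has a positive lower bound on $(0,1)$. For $R$ large, depending on $\tau$, the derivative $\Theta_R'$ then has a positive lower bound on $(0,1)$.

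The same substitution, with $u\in(0,1)$, applies to $\Theta_1$. The term containing $m_2$ has derivative of order $(1-c)^{-7/6}$ with a positive coefficient, and the other terms have derivative $O((1-c)^{-1/2})$. Hence $\Theta_1'>0$ on some interval $(c_1,1)$.

\textbf{Properties (3) and (4).} Let $y_0=\rho\dot s$ be the normal component of the Killing field $\del_\theta$ along the geodesic. It satisfies $y_0'=1/(1+m)$. At the circle $\rho=L$ it is negative on entry and positive on exit, with $|y_0|=\sqrt{L^2-c^2}$.

For an orthogonal Jacobi field $y$, the Wronskian $W=y'y_0-yy_0'$ is the variation of $c$. The ratio $\vartheta=y/y_0$ is the variation of the angle at which the geodesic crosses the circle. Hence $\vartheta_{\rm out}-\vartheta_{\rm in}=\Theta_L'(c)W$. Since $yy'=y_0y_0'\vartheta^2+W\vartheta$, we obtain
\begin{equation}\label{eq:gain}
(yy')_{\rm out}-(yy')_{\rm in}=\Theta_L'(c)W^2+|y_0|\,y_0'\,(\vartheta_{\rm in}^2+\vartheta_{\rm out}^2).
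\end{equation}
For $L=R$ this form is positive definite whenever $|c|<1$. Negative $c$ follows by symmetry, and $c=0$ follows by continuity and the uniform lower bound on $\Theta_R'$. For $L=1$ we have $y_0'=0$, and the form is nonnegative when $c_1<|c|<1$.

For a geodesic which crosses the neck, let $q^L$ equal $yy'$ outside $\{\rho\leq L\}$. Inside, let it interpolate linearly in time between the entry and exit values of $yy'$. Choose a continuous function $0\leq\chi\leq1$ which vanishes on a neighborhood of $[0,c_1]$ and equals $1$ near $1$. Put
$$q=\chi(|c|)\,q^1+(1-\chi(|c|))\,q^R .$$
For all other geodesics put $q=yy'$. For geodesics of other speeds, use the Clairaut constant of the unit speed reparametrization.

When $|c|$ is close to $1$, we have $q=yy'$ outside the neck. So $q$ is continuous at every nonzero vector not tangent to the neck. It is nondecreasing by \eqref{eq:gain}, because $K\leq0$ outside the neck. It lies between the entry and exit values of $yy'$ on the circle $\rho=R$, so it has signature $(1,1)$.

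Finally, suppose that $q$ is constant until the geodesic leaves the lens. If the geodesic does not cross the neck, then $(y')^2-Ky^2=0$ with $K\leq0$ gives $y'=0$. If it crosses the neck and $\chi(|c|)<1$, then $q^R$ is constant, so $y=0$ by \eqref{eq:gain}. If $\chi(|c|)=1$, then $(y')^2-Ky^2=0$ on the part of the outgoing leg under consideration. Either this part meets $1<\rho<2$, which forces $y=0$, or it lies in the flat region, where $y'=0$. \qed

\end{document}
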